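\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\G}{\mathcal G}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ep}{\epsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\title{Quenched convergence of percolation on uniform quadrangulations with boundary to CLE$_6$ on $\sqrt{8/3}$-Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be a free Boltzmann quadrangulation with simple boundary. Gwynne and Miller proved that $Q$, decorated by one exploration path of critical face percolation, converges in law to a Brownian disk decorated by an independent SLE$_6$. We show that this convergence is quenched and that it extends to all percolation interfaces: any number of conditionally independent percolations on the same map converge jointly to conditionally independent CLE$_6$'s on the same Brownian disk. We also treat uniform quadrangulations with a prescribed number of faces. As a consequence, the Cardy--Smirnov embedding of $Q$ converges to the conformal embedding of the Brownian disk. The proof combines the black noise property of continuum percolation with a quenched one-arm estimate.
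\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Percolation on a random planar map has two layers of randomness, the map and the coloring. Gwynne and Miller \cite{GM} proved that a free Boltzmann quadrangulation with simple boundary, together with one exploration path of critical face percolation, converges to chordal SLE$_6$ on a Brownian disk. This is an \emph{annealed} statement, since it averages over both layers. It does not identify the crossing probabilities of a typical map, which might depend on microscopic features that leave no trace in the Brownian disk.

The \emph{quenched} statement is that the conditional law of the percolation given the map converges. As pointed out in \cite[Section 1.1.3]{GM}, this amounts to the joint convergence of several independent percolations on one map, and it is what one needs in order to embed the map conformally by means of percolation. In this paper we prove the quenched statement for the model of \cite{GM}. There are four steps.
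\begin{enumerate}
\item Extend the annealed convergence from one path to the whole loop ensemble.
\item Show that, in any subsequential limit of two percolations on one map, the first one inside a square is independent of both of them outside it.
\item Show that, given the map, an interface is unlikely to reach a given small ball, simultaneously for most locations of the ball.
\item Deduce from these two properties that the two limits are independent.
\end{enumerate}

\subsubsection{Earlier work}

The closest result is due to Holden and Sun \cite{HS}. They proved quenched convergence, and convergence of the Cardy embedding, for site percolation on loopless triangulations with free area. To our knowledge no other percolation model on uniform planar maps has been treated. Their proof builds on a bijection special to that model, on the annealed loop convergence of \cite{GHS}, on scaling limits of pivotal measures, and on the ergodicity of Liouville dynamical percolation \cite{GHSS}. Face percolation on quadrangulations has no color symmetry, its interfaces differ from its exploration paths, and no scaling limit of its pivotal measure is available.

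Quenched results for Voronoi percolation were derived from noise sensitivity by Ahlberg, Griffiths, Morris and Tassion \cite{AGMT}, who resample single points of the environment. We do not have such a local description of a random map given its scaling limit, but their argument motivated step 4.

\subsubsection{Remarks on proof strategy}

Step 1 follows the iteration of Camia and Newman \cite{CN}, which \cite{GHS} carried out for triangulations. The extra work here comes from black paths that slip through vertices of the explored region.

Step 3 flips pivotal faces, an idea that we take from \cite{HS}. We need only the order of magnitude of their number, which comes from random walk estimates of the kind used by Angel and Curien \cite{AC}.

Step 4 uses the factorization theorem of Schramm and Smirnov \cite{SS} and the revealment inequality of Schramm and Steif \cite{SSt}. As with selective noise sensitivity \cite{GPS10}, one can find a very sparse family of tiny squares outside which the configuration says almost nothing about a given observable. We reveal these squares one at a time. By step 2, the resulting martingales for the two percolations can be correlated only through increments at the same square. By step 3, that contribution is small.

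\subsection{Preliminary definitions}

Finite quadrangulations always have simple boundary, and $|Q|$ is the number of inner faces. The \emph{free Boltzmann law} with a given perimeter assigns to a rooted quadrangulation a probability proportional to $12^{-|Q|}$. Faces are independently white with probability $3/4$ and black otherwise. Consecutive faces of a \emph{white path} share an edge, and those of a \emph{black path} share a vertex. A white (resp.\ black) path or cluster is \emph{attached} to a boundary arc if one of its faces has a side (resp.\ a vertex) on the arc.

A boundary condition colors external faces glued along the boundary. \emph{Interfaces} are the boundary curves of white clusters, oriented with white on the left \cite[Section 3.4]{GM}. For a monochromatic boundary they are all loops. For a \emph{Dobrushin} boundary, with a white left arc and a black right arc, there is in addition one chordal interface.

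The \emph{exploration} of \cite{GM} keeps an unexplored quadrangulation whose white left arc and black right arc meet at the target and at a vertex that we call the \emph{junction}. At each step it peels the left edge at the junction, that is, it reveals the face on this edge and its color. The components separated from the target are left or right \emph{bubbles} and are not explored further. The exposed sides of the face join the arc of their color. The \emph{exploration path} runs through the peeled edges.

Put $\mathbf c=2^{3/2}/3$, and let $\mathbf s$ be the time constant of \cite{GM}. We divide boundary lengths by $\mathbf c n^{1/2}$, distances by $\mathbf c^{1/2}n^{1/4}$, numbers of faces by $n$, and numbers of steps by $\mathbf s n^{3/4}$. We write $\fQ^n$ for the rescaled map $Q^n$ with its metric, area measure and boundary path, and $\fH=(H,d,\mu,\xi)$ for a free Brownian disk. By \cite{MS}, $\fH$ is a $\sqrt{8/3}$-quantum disk whose conformal structure is determined by its metric and measure. So SLE$_6$ and CLE$_6$ on $H$ are well defined.

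We use the Gromov--Hausdorff--Prokhorov--uniform--loop (GHPUL) topology of \cite{GHS}, with finitely many curves and loop ensembles. After embedding two spaces in a common one, it compares sets, measures and curves in the Hausdorff, Prokhorov and uniform distances. Two ensembles are $\ep$-close if their loops of diameter greater than $\ep$ can be matched with loops of the other within distance $\ep$, up to oriented reparameterization.

\subsection{Main results}

Let $Q^n$ be a free Boltzmann quadrangulation whose left and right arcs have rescaled lengths tending to $\fl_L,\fl_R>0$. Given $Q^n$, sample independent colorings indexed by $i\ge1$. For the $i$th one, let $\eta_i^n$ be the rescaled exploration path and let $\Gamma_i^n$ be the loop ensemble for the white boundary condition.

Let $\fH$ have perimeter $\fl_L+\fl_R$, and let $\Gamma_1,\Gamma_2,\dots$ be conditionally independent CLE$_6$'s on $H$. Let $\eta_i$ be the chordal SLE$_6$ from $\xi(0)$ to $\xi(\fl_R)$ determined by $\Gamma_i$, in quantum natural time.

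\begin{thm}\label{main}
For every $k\ge1$,
\[
\big(\fQ^n,(\eta_i^n,\Gamma_i^n)_{i\le k}\big)\longrightarrow\big(\fH,(\eta_i,\Gamma_i)_{i\le k}\big)
\]
in law for the GHPUL topology.
\end{thm}

The case $k=1$, without the loops, is \cite[Theorem 1.2]{GM}. Our next result removes the randomness of the area.

\begin{thm}\label{fixed}
Let $\fa>0$ and $N_n/n\to\fa$. Theorem \ref{main} remains true if $Q^n$ is uniform among quadrangulations with the given perimeter and $N_n$ inner faces, and the limit is conditioned on $\mu(H)=\fa$.
\end{thm}

Conditioning on $\mu(H)=\fa$ means conditioning on $|\mu(H)-\fa|\le\delta$ and letting $\delta\to0$. That this weak limit exists for every $\fa$ is part of the statement.

Return to the free Boltzmann law. Fix boundary edges $a,b,c$, in counterclockwise order, whose rescaled positions converge to distinct points. Explore from $b$ to $c$, with the arc containing $a$ white. Let $E_a(v)$ be the event that the face $v$ lies in the bubble containing $a$. This is the exploration form of Smirnov's separation event \cite{Sm}. Define $E_b,E_c$ cyclically, and define the \emph{Cardy--Smirnov embedding}
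\[
\operatorname{Cdy}^n(v)=\big(\PP[E_a(v)\mid Q^n],\ \PP[E_b(v)\mid Q^n],\ \PP[E_c(v)\mid Q^n]\big).
\]
Let $\phi$ be the conformal embedding of $H$ onto the triangle $\{x+y+z=1,\ x,y,z\ge0\}$ that sends the limits of $a,b,c$ to $(1,0,0),(0,1,0),(0,0,1)$.

\begin{thm}\label{cardy}
One can couple the maps, and embed them isometrically in a common space with $H$, so that $\fQ^n\to\fH$ and $\max_v|\operatorname{Cdy}^n(v)-\phi(\pi(v))|\to0$ in probability. Here $\pi(v)$ is a point of $H$ nearest to $v$.
\end{thm}

In particular, the area measure of the embedded map converges to the $\sqrt{8/3}$-LQG area measure, and crossing probabilities given the map satisfy Cardy's formula.

\subsection{Other scaling limit results}

The local coupling that deduces \cite[Theorem 1.3]{GM} from \cite[Theorem 1.2]{GM} applies to any finite number of colorings. So Theorem \ref{main} also gives the quenched convergence of the exploration path in the half-plane. We do not treat the sphere or other families of maps, and we obtain no rate of convergence.

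\subsection{Outline}

Section \ref{sec-prelim} collects known results and two continuum estimates. Section \ref{sec-peel} contains peeling estimates. Sections \ref{sec-loops}, \ref{sec-local} and \ref{sec-arm} carry out steps 1, 2 and 3. Section \ref{sec-final} carries out step 4 and proves the three theorems.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notational conventions}

A \emph{disk} is a free Boltzmann quadrangulation with a critical coloring. Quantities are rescaled, except when we explicitly count edges, faces or steps. An object is \emph{macroscopic} if its rescaled size has a positive limit. We write w.h.p.\ for ``with probability tending to $1$''. We say that $X_n$ is \emph{bounded below in probability} if $1/X_n$ is tight. We freely pass to subsequences, and to couplings in which countably many convergences hold almost surely inside a common compact space.

Let $p_\ell(N)$ be the probability that a disk $D$ with $\ell$ boundary edges has $N$ faces. The enumeration formula \cite[(3.2)]{GM} and Stirling's formula give
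\begin{equation}\label{area}
p_\ell(N)\le C\ell^3N^{-5/2},\qquad \EE|D|\asymp\ell^2,\qquad np_\ell(N)-\varphi_\fl(N/n)\to0 .
\end{equation}
Here $\varphi_\fl(\fa)=\fl^3(2\pi\fa^5)^{-1/2}e^{-\fl^2/(2\fa)}$. The convergence is uniform in $N$, and in the rescaled perimeter $\fl$ over compact subsets of $(0,\infty)$.

\subsection{The scaling limit of one exploration}

Given the revealed faces, the unexplored components of a peeling process are independent disks. Let $W=(W^L,W^R)$ be the change in the numbers of edges of the two arcs during an exploration, and let $Z^n$ be its rescaled version. We use the following facts from \cite[Sections 3.2 and 4.1, Lemma 4.6]{GM}.
\begin{itemize}
\item In the half-plane, $W$ is a centered random walk whose steps have size at least $k$ with probability $O(k^{-3/2})$.
\item In a disk, the law of the exploration up to a stopping time has bounded density with respect to the half-plane law, on the event that it has not ended and has kept a fixed fraction of its perimeter.
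\item If both arcs have at least $k$ edges, the next step covers more than $k$ edges with probability $O(k^{-3/2})$. This follows from the asymptotics \cite[(3.1)]{GM} of the partition function.
\end{itemize}

\begin{thm}[\cite{GM}]\label{gm}
In the setting of Theorem \ref{main}, the following hold for one coloring.
\begin{enumerate}
\item $(\fQ^n,\eta^n,Z^n)\to(\fH,\eta,Z)$. Jointly, the bubbles, ordered by perimeter, converge to the components of $H\setminus\eta$. This includes their internal metrics, measures, boundary paths and inclusion maps. These components correspond to the jumps of $Z=(L,R)$, and given $Z$ they are independent Brownian disks.
\item Before its terminal time $\sigma_0$, the process $Z$ is locally absolutely continuous with respect to two independent $3/2$-stable processes with no upward jumps. If $L_u=L_t=\inf_{[u,t]}L$, then $\eta(u)=\eta(t)$. This remains true for $u<0$ if we put $L_u=u$ and let $\eta(u)$ be the point of the left arc at length $|u|$ from the root. The same holds for $R$.
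\item For each $\ep>0$ there is $\delta>0$ such that, with probability at least $1-\ep$, every subgraph of $Q^n$ whose boundary has diameter at most $\delta$ has diameter at most $\ep$. The diameter of $\partial H$ has moments of all orders.
\end{enumerate}
\end{thm}

These statements are Theorems 1.2 and 2.5, Lemmas 2.8, 5.3 and 5.7, and Sections 7.1--7.3 of \cite{GM}. The pair $(\fH,\eta)$ is almost surely determined by $Z$ and the bubbles (\cite{DMS}; for disks see \cite{AG} and \cite[Section 3]{GHS}). Hence part 1 can be iterated, as in \cite{GHS}. If we explore a bubble between two points chosen by boundary length, then, given $\fH$ and the earlier curves, the limit is an SLE$_6$ in that bubble.

\subsection{Liouville quantum gravity near a fixed point}

Include in $\fH$ two independent uniform boundary points. Identify $H$ with $\overline\DD$ by sending these and the root to three fixed points. On compact subsets of $\DD$, the resulting field $h$ is absolutely continuous with respect to a whole-plane Gaussian free field \cite{Ce}. The metric is local, and it satisfies Weyl scaling and the coordinate change rule \cite{GM21}.

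We write $B_s(z)$ for metric balls, $\BB_r(z)$ for Euclidean balls, and $\hgt(z)=d(z,\partial H)$. We say that $s$ is \emph{$\Lambda$-regular} for $z$ if the component containing $z$ of $\{\hgt\ge\hgt(z)-4s\}$ has diameter less than $\Lambda s$ and area less than $\Lambda s^4$.

\begin{lem}\label{typical}
Let $K\subset\DD$ be compact and $\zeta,\delta>0$. There is $\Lambda$ such that, for all small $s$ and all $z\in K$, the following holds with probability at least $1-\delta$: the scale $s$ is $\Lambda$-regular for $z$, $\mu(B_s(z))\ge s^5$, and
\[
\BB_{s^{6/5+\zeta}}(z)\subset B_s(z)\subset\BB_{s^{6/5-\zeta}}(z).
\]
\end{lem}

\begin{proof}
We check local events, so it suffices to treat a whole-plane field, whose law modulo constants is translation invariant. Let $h_r(z)$ be the circle average. Distances in $\BB_r(z)$ scale like $r^{5/6}e^{h_r(z)/\sqrt6}$, and areas like the fourth power of this factor. Let $r(s)$ be the largest $r\le1$ at which the factor equals $s$.

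Since $h_{e^{-t}}(z)$ is a Brownian motion, $\log r(s)/\log s\to6/5$ in probability. By the strong Markov property, the surface $\BB_{r(s)}(z)$, with distances divided by $s$ and areas by $s^4$, has a law that does not depend on $s$. Applying this at $s$ and at powers of $s$ close to $1$ gives the last two assertions.

Almost surely this fixed surface contains a loop around its center whose length is smaller than its distance to the center. Indeed, Weyl scaling gives positive probability to such a loop at each Euclidean dyadic scale, and the field is ergodic under dilations. Apply this at $r(\Lambda's)$ with $\Lambda'$ large. With probability close to $1$ we obtain a loop $\gamma$ around $z$ such that $d(z,\gamma)\ge\operatorname{diam}\gamma+5s$, enclosing a region of diameter less than $\Lambda s$ and area less than $\Lambda s^4$. Every path from $\partial H$ to $z$ meets $\gamma$. Therefore $\hgt\le\hgt(z)-5s$ on $\gamma$, and $s$ is $\Lambda$-regular.
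\end{proof}

\subsection{CLE$_6$ as a noise}

We recall the Camia--Newman description of a CLE$_6$ $\Gamma$ \cite{CN,HS}. Given a boundary arc $J$, the ensemble determines an SLE$_6$ between the endpoints of $J$. Each excursion of this curve from $J$ cuts off a bubble adjacent to $J$. The loops touching $J$ are these excursions, closed up by conditionally independent SLE$_6$'s in the corresponding bubbles. Given all these curves, the other loops form independent CLE$_6$'s in the remaining components.

For open $U\subset\DD$, let $\G_U$ be the completed $\sigma$-algebra generated by the oriented loop segments contained in $U$. By the symmetries of the triangular lattice, the law of the segments in $\DD$ is invariant under reflection and under reversal of all orientations.

\begin{lem}\label{factor}
Cut $\DD$ into open cells $U_i$ by a square grid. The $\G_{U_i}$ are independent and generate $\sigma(\Gamma)$. If $U$ is the interior of the union of some closed cells, then $\G_U$ is generated by the $\G_{U_i}$ of those cells.
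\end{lem}

\begin{proof}
Take a joint limit on the triangular lattice of the loop ensemble, the quad-crossing configuration $\omega$, and the ensembles $\Gamma_{U_i}$ obtained by putting a white boundary on each cell. Segments in disjoint open sets are independent, since this is so on the lattice.

In a simply connected domain with piecewise smooth boundary, the loop ensemble and the quad-crossing configuration determine each other (\cite[Section 2.3]{GPS13}, \cite[Section 6]{HS}). By \cite[Theorem 1.19]{SS}, $\omega$ is determined by its restrictions to the cells. So the $\Gamma_{U_i}$ determine $\Gamma$.

The segments of $\Gamma_{U_i}$ inside $U_i$ are those of $\Gamma$, and they determine $\Gamma_{U_i}$. Indeed, seen from a fixed boundary point, each loop touching $\partial U_i$ consists of one outer excursion, recognized by its orientation, and the maximal excursions nested under it.

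Finally, $\G_U$ contains the $\sigma$-algebras of the cells in $U$ and is independent of the others. This gives the last claim.
\end{proof}

Call $f(\Gamma)$ \emph{local} if, for some $\delta>0$ and compact $K\subset\DD$, it is a bounded function of the segments of diameter at least $\delta$ contained in $K$. Local functions are dense in $L^2$.

\begin{lem}\label{noise}
There is a universal $\beta\in(0,1/2)$ with the following property. For each local $f$ and each small $r$ with $r^{-\beta}\in\mathbb N$, there is a deterministic family $\mathcal W_r$ of closed grid squares of side $r^{1+\beta}$, meeting $K$ and at mutual distances at least $r$, such that
\[
\big\|\EE[f\mid\G_{\DD\setminus\bigcup\mathcal W_r}]-\EE f\big\|_2\to0\qquad\text{as }r\to0 .
\]
\end{lem}

\begin{proof}
Let $f=\sum_Sf_S$ be the Hoeffding decomposition over cells of side $r$. Draw a uniformly shifted net of horizontal and vertical lines of mesh $\delta/2$, and query the cells near its intersection with $K$. Then keep querying any cell that comes within distance $r$ of a known segment in $K$ meeting the net. By Lemma \ref{factor}, each decision depends only on the cells already queried, and at the end $f$ is determined. A cell at distance more than $\sqrt r$ from the net is queried only if a loop crosses an annulus of radii $O(r)$ and $\sqrt r$ around it. By the Russo--Seymour--Welsh estimate, each cell is therefore queried with probability at most $\theta=Cr^{c_0}$, where $c_0\in(0,1)$ is universal.

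We repeat the argument of \cite{SSt}. Let $g=\sum_{|S|=k}f_S$. Let $\mathcal J$ be the queried set and $\mathcal F$ the information obtained. Given $\mathcal F$, the components of order $k$ of $g$ in the unqueried cells are the $f_S$ with $S\cap\mathcal J=\emptyset$. Hence
\[
\|\EE[g\mid\mathcal F]\|_2^2\le\sum_{|S|=k}\PP[S\cap\mathcal J\ne\emptyset]\,\|f_S\|_2^2\le k\theta\|g\|_2^2 .
\]
Since $\|g\|_2^2=\EE[f\,\EE[g\mid\mathcal F]]$, we get $\|g\|_2^2\le k\theta\|f\|_2^2$. So the orders $1\le k\le r^{-c_0/3}$ have total weight $o(1)$.

Put $\beta=c_0/10$ and refine the decomposition to squares of side $r^{1+\beta}$. Mark each square meeting $K$ independently with probability $r^{2\beta}$. Let $\mathcal W_r$ consist of the marked squares with no other marked square within distance $r$. Each square belongs to $\mathcal W_r$ with probability at least $cr^{2\beta}$, independently for squares more than $3r$ apart. A set $S$ of such squares that meets more than $r^{-c_0/3}$ cells thus avoids $\mathcal W_r$ with probability at most $\exp(-cr^{2\beta-c_0/3})=o(1)$. The squared norm in the statement is the sum of $\|f_S\|_2^2$ over nonempty $S$ avoiding $\mathcal W_r$. Its mean tends to $0$, so a deterministic choice exists.
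\end{proof}

\section{Peeling estimates}\label{sec-peel}

In this section we estimate how often an exploration touches the boundary, and draw two consequences. We first record the structure of the revealed faces.

Each revealed face contains the junction of its step. Hence every revealed black face is joined to the initial right arc by revealed black faces, and the faces along the current right arc form a black path.

Each edge of the current left arc is a side of a revealed or external white face, its \emph{owner}. The \emph{parent} of a revealed white face is the owner of the edge that was peeled to reveal it. Each external white face is the parent of the next one towards the root. The ancestors of a white face form a white path. By induction, all current owners lie in order on the \emph{ancestor line} of the owner of the next peeled edge.

A step is a \emph{left contact} if it covers an edge of the initial left arc. Right contacts are defined similarly. After a contact, at most three edges of the corresponding arc are not on the initial boundary.

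\subsection{Contacts with the boundary}

\begin{lem}\label{exc}
Suppose that at some step both arcs have at least $10m$ edges, and that at most three edges of the left arc are not on the initial boundary. The conditional probability that $W$ moves by at least $m$, up to and including the next left contact, is at most $Cm^{-1/2}$. The same holds on the right.
\end{lem}

\begin{proof}
Let $T$ be the number of steps until this contact or this displacement occurs. Consider first the half-plane. Before the contact, $W^L$ does not fall more than $3$ below its starting value. By the duality lemma for random walks, a centered walk killed in this way visits each level a bounded number of times in expectation. Thus $\EE T\le Cm$.

Take a smooth $\psi:\mathbb R^2\to[0,1]$ with $\psi(0)=0$ and $\psi=1$ outside the open unit ball. Let $X$ be a step of $W$. Since $X$ is centered,
\[
|\EE\psi((w+X)/m)-\psi(w/m)|\le C\,\EE\min(|X|^2/m^2,|X|/m)\le Cm^{-3/2}.
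\]
Optional stopping bounds the probability in question by $Cm^{-3/2}\EE T\le Cm^{-1/2}$.

In a disk, the density with respect to the half-plane law is bounded before $T$, so again $\EE T\le Cm$. It is also bounded at $T$ if the last step covers at most $m$ edges. The remaining event has probability at most $Cm^{-3/2}\EE T$.
\end{proof}

\begin{lem}\label{contacts}
Fix times $0\le r<a<b$, and define contacts relative to the disk that is unexplored at time $r$. On the event that $b<\sigma_0$ and $\inf_{[r,b]}L<\inf_{[r,a]}L$, the number of black left contacts during $(a,b)$, divided by $n^{1/4}$, is bounded below in probability. On the analogous event for $R$, w.h.p.\ a white face with a side on the right arc of that disk is revealed during $(a,b)$.
\end{lem}

\begin{proof}
A stable process goes below its starting point immediately. So after the first contact following time $a$, the running infimum decreases by a further positive amount before time $b$. Apply Lemma \ref{exc} and Markov's inequality to the displacements between contacts, truncated at $\delta n^{1/2}$. As long as both arcs have more than $20\delta n^{1/2}$ edges, the next $\theta n^{1/4}$ displacements sum to more than $\delta n^{1/2}$ with probability at most $C\theta\delta^{-1/2}$. Hence the number of contacts is at least of order $n^{1/4}$.

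The color of a revealed face is independent of its shape, so each contact is black with conditional probability $1/4$. After a white right contact the junction is on the initial right arc. The next face is then white, with a side on that arc, with probability bounded below.
\end{proof}

A \emph{half-circuit} around a boundary point $x$ is a monochromatic path attached to the boundary on both sides of $x$.

\begin{lem}\label{half}
Fix a boundary point $x$ of a macroscopic disk by its position along the boundary, and let $\ep>0$. There is $\delta>0$ such that the following holds for large $n$ with probability at least $1-\ep$. There are half-circuits of both colors, each enclosing a subset of $B_\ep(x)$ that contains $B_\delta(x)$.
\end{lem}

\begin{proof}
Explore from $x$ for a small time $t$. The explored region has small diameter. If $r$ is much smaller than $t$, then with probability close to $1$ both conclusions of Lemma \ref{contacts} occur alternately, several times, during $(r,t)$.

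Consider a black left contact that follows a white right contact. The revealed faces along the right arc at that step form a black half-circuit. Next consider a white face with a side on the right arc that follows a black left contact. Its revealed ancestors form a white half-circuit. Both paths consist of faces revealed during $(r,t)$, and $\eta([r,t])$ is at positive distance from $x$.
\end{proof}

A half-circuit of the color of the boundary is crossed by no interface. Around a point where the boundary color changes, it is crossed by the chordal interface exactly once, and by no other. In both cases, changes made inside the half-circuit do not affect the interfaces outside it.

\subsection{White connections to a boundary arc}

For a boundary edge $e$ and a boundary arc $J$, write $e\leftrightarrow J$ if some white path is attached to both.

\begin{lem}\label{second}
Consider a disk with $\ell$ boundary edges. If $e$ is $m$ edges away from $J$ along the boundary, then $\PP[e\leftrightarrow J]\le Cm^{-1/2}$. The number $N_J$ of edges $e\notin J$ with $e\leftrightarrow J$ satisfies $\EE N_J^2\le C\ell$.
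\end{lem}

\begin{proof}
We may assume that $m$ is large. Explore from $e$ towards the antipodal edge. Stop at the first black left contact, at which time the white cluster of $e$ is separated from the unexplored disk. Stop earlier if, for some $k$, the walk $W$ moves by $m/(100k^2)$ after the $(k-1)$th left contact and no later than the $k$th. In that case put $\kappa=k$, and otherwise put $\kappa=\infty$.

If $\kappa=\infty$, fewer than $m$ boundary edges have been covered, so $e\not\leftrightarrow J$. By Lemma \ref{exc}, $\PP[\kappa=k]\le C(3/4)^kk\,m^{-1/2}$. This proves the first claim, and also $\EE[\kappa;\kappa<\infty]\le Cm^{-1/2}$.

Condition on the stopped exploration, with $\kappa<\infty$. Consider the boundary edges between $e$ and $J$ on the left of $e$. They are covered only at left contacts or at the last step. Apart from $O(\kappa)$ edges, they therefore form $O(\kappa)$ arcs, each on the boundary of an unfilled component. An edge of such an arc that is connected to $J$ must be connected, within its component, to a boundary edge outside the arc. By the first claim, the conditional expected number of these edges is at most $C\kappa\ell^{1/2}$. Summing over $e$ gives
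\[
\EE N_J^2\le\EE N_J+C\ell^{1/2}\sum_{m\le\ell}m^{-1/2}\le C\ell.\qedhere
\]
\end{proof}

\section{Annealed convergence of the loops}\label{sec-loops}

The goal of this section is the following proposition.

\begin{prop}\label{annealed}
Theorem \ref{main} holds for $k=1$.
\end{prop}

We first show that black paths cannot travel far through the vertices of the explored region. We then compare the loops of a disk with those of its bubbles, and iterate.

\subsection{Pockets}

Let $y$ be a vertex between two consecutive edges of the current left arc. The part of the ancestor line between their owners, closed up through $y$, encloses a possibly empty region outside the unexplored disk. We call it the \emph{pocket} of $y$. A black path can enter or leave the pocket only through $y$.

\begin{lem}\label{pocket}
The largest diameter of a bubble, other than the $m$ of largest perimeter, tends to $0$ in probability as $n\to\infty$ and then $m\to\infty$. The largest diameter of a black path that starts at some $y$ and stays in its pocket, over all steps and all $y$, tends to $0$ in probability.
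\end{lem}

\begin{proof}
Almost surely, $L$ goes below its new value immediately after each jump, and it never jumps from its running infimum since a rational time. We use this without further comment.

Up to two edges, the boundary of a bubble is a subarc of the boundary of the unexplored disk. Two edges of the left arc at vanishing boundary distance were exposed at limiting times $u\le t$ such that either $u=t$ or $L_u=L_t=\inf_{[u,t]}L$. They therefore converge to the same point. The right arc is similar. Part 3 of Theorem \ref{gm} now gives the first claim.

For the second claim, take any sequence of pockets. Let $q$ be the later of the two owners, and suppose that its time of revealment converges to $t$. Suppose that some face of the enclosing path is revealed at a time converging to $u<t$, where external faces have negative times. Then
\begin{equation}\label{ancestor}
L\ge L_u\quad\text{on }[u,t).
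\end{equation}
Otherwise, choose a rational $r$ just before $u$, or $r=0$ if $u\le0$. Lemma \ref{contacts} provides a black face, revealed during $(u,t)$, that covers the left arc beyond all edges exposed by the face in question and its descendants. That face is then not an ancestor of $q$, a contradiction.

Let $\lambda$ be the limiting level of $y$ in the left arc, measured like $L$. Since $y$ is not covered, $L_u\ge\lambda$. When $q$ is revealed, $W^L$ is within $3$ of the level of $y$.

Suppose first that $q$ is not revealed at or after a macroscopic left jump whose time converges to $t$. Then $L_{t-}=\lambda$. Together with \eqref{ancestor}, this gives $L_u=L_{t-}=\inf_{[u,t)}L$, and so $\eta(u)=\eta(t)$. The enclosing path thus has vanishing diameter, and so does the pocket.

Suppose instead that there is such a jump, and let $B$ be its bubble. The pockets present just before the jump all fall under the first case, because a pocket created at an earlier macroscopic jump is covered at once. Our pocket is contained in the union of these pockets, the bubble $B$, and a set of vanishing diameter near $\eta(t)$. The earlier pockets are dead ends. Hence a macroscopic black path from $y$ yields a macroscopic black path in $B$ starting near the face that closed $B$. Lemma \ref{half} in $B$ excludes this.
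\end{proof}

\subsection{The loops of a disk and of its bubbles}

Give every left bubble the white boundary condition, and every right bubble the black one. These agree with the colors of the adjacent faces, except at the face that closes the bubble.

\begin{lem}\label{dobrushin}
With a Dobrushin boundary, the chordal interface converges to $\eta$ up to reparameterization. Up to errors tending to $0$, the macroscopic loops are exactly the macroscopic loops of the macroscopic bubbles.
\end{lem}

\begin{proof}
Let $\gamma_j$ be the initial part of the interface determined by the colors outside the disk that is unexplored after step $j$. It ends at the junction \cite[Lemma 3.1]{GM}. The interface cannot cross the ancestor line or the black faces along the right arc. So $\gamma_j\setminus\gamma_{j-1}$ stays in the face $q$ revealed at step $j$, the bubbles closed by $q$, and the pockets at their vertices.

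In a right bubble it follows a white cluster attached to $q$. In a left bubble it follows a black cluster attached to $q$, with detours into pockets. Lemma \ref{half} bounds these clusters in the largest bubbles. Lemma \ref{pocket} bounds the other bubbles and the detours. The increments $\gamma_j\setminus\gamma_{j-1}$ thus have uniformly vanishing diameter, which proves the first claim.

Each loop is the outer boundary of a cluster that is not attached to the arc of its own color. Such a cluster contains no revealed face. If it is white, or if it is black and meets a right bubble, it lies in a single bubble. Otherwise it consists of black clusters of the left bubbles closed at one step, namely the last such step, together with parts of their pockets. Conversely, every cluster of a bubble that is attached neither to a boundary of its own color nor to the closing face arises in this way. By Lemma \ref{pocket}, the pockets change the loops by $o(1)$. By Lemma \ref{half}, the closing faces affect no macroscopic loop.
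\end{proof}

Now let the boundary be monochromatic, and explore as if one arc $J$ had the other color. A bubble is \emph{mixed} if its boundary contains an edge of $J$. Give each mixed bubble the Dobrushin boundary condition, with the true color on $J$.

\begin{lem}\label{mono}
Up to errors tending to $0$, the macroscopic loops are the macroscopic loops of the macroscopic bubbles, together with one loop for each macroscopic mixed bubble. That loop is the excursion of $\eta$ from $J$ that cuts off the bubble, followed by the chordal interface of the bubble.
\end{lem}

\begin{proof}
Clusters not attached to $J$ are treated as in Lemma \ref{dobrushin}. So are clusters of the boundary color, which give loops only if they are not attached to $J$. Consider the clusters of the other color that are attached to $J$.

Call a step a \emph{cut} if it reveals a face of the boundary color attached to $J$. This face is joined to the opposite arc by a path of its own color. So each cluster under consideration lies between two consecutive cuts. By Lemma \ref{contacts}, the time interval between consecutive cuts converges either to a point or to an excursion interval of $\eta$ from $J$. In the first case these clusters have vanishing diameter, by Lemmas \ref{half} and \ref{pocket}.

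In the second case exactly one macroscopic mixed bubble $B$ is closed during the interval. The faces of the other color revealed during the excursion belong to one cluster $C$. An edge of the outer boundary of $C$ borders either the cluster of the opposite arc or a cluster attached to $J$, possibly $J$ itself. Edges of the first kind lie on the chordal interface of Lemma \ref{dobrushin}, which follows the excursion. Edges of the second kind lie in the mixed bubbles closed during the interval, or in their pockets.

Apply Lemma \ref{half} at the two marked points of $B$, and use Lemma \ref{pocket}. Up to $o(1)$, the edges of the second kind in $B$ and its pockets form the chordal interface of $B$. All remaining edges are within $o(1)$ of an endpoint of the excursion. So the outer boundary of $C$ is the stated loop. The same half-circuits show that any other macroscopic cluster between the two cuts, and attached to $J$, gives a loop of $B$.
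\end{proof}

\subsection{Proof of Proposition \ref{annealed}}

A \emph{round} in a monochromatic disk consists of the exploration of Lemma \ref{mono}, followed by the explorations of its mixed bubbles. It leaves only monochromatic disks. Start with the exploration $\eta^n$, and in later rounds take $J$ to be half of the boundary. By the iteration of Theorem \ref{gm} and by Lemmas \ref{dobrushin} and \ref{mono}, the loops found in finitely many rounds converge, jointly with $(\fQ^n,\eta^n)$. Their limits are the loops given by the Camia--Newman description of a CLE$_6$ on $H$. The other macroscopic loops lie, up to $o(1)$, in the remaining disks. It remains to check that these become small.

In the limit the remaining disks $D$ are Brownian disks given their perimeters $\fl(D)$, and their interiors are disjoint. After one round, $\sum\mu(D)^{5/4}<\mu(H)^{5/4}$. Moreover $\EE[\mu(D)^{5/4}\mid\fl(D)]$ is a finite constant times $\fl(D)^{5/2}$. By scaling, each later round multiplies $\EE\sum\fl(D)^{5/2}$ by a constant smaller than $1$. Part 3 of Theorem \ref{gm} gives $\EE\sum(\operatorname{diam}\partial D)^5\to0$. Since $H$ is a topological disk, $\max_D\operatorname{diam}D\to0$. Lemma \ref{pocket} handles the small discrete bubbles in each round. \qed

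\section{Locality of subsequential limits}\label{sec-local}

By Proposition \ref{annealed}, the family $(\fQ^n,(\eta_i^n,\Gamma_i^n)_{i\ge1})$ is tight. Until the proof of Theorem \ref{main} is complete, $(\fH,(\eta_i,\Gamma_i)_{i\ge1})$ denotes a subsequential limit, embedded in $\overline\DD$. Each $\Gamma_i$ is a CLE$_6$ independent of $\fH$. By de Finetti's theorem there is a random law $\nu$ such that, given $(\fH,\nu)$, the $\Gamma_i$ are i.i.d.\ with law $\nu$. We must show that $\nu$ is deterministic. In this section we prove the following.

\begin{prop}\label{local}
For each open square $B$ with $\overline B\subset\DD$, the $\sigma$-algebra $\G_B(\Gamma_1)$ is independent of
\[
\sigma(\fH)\vee\G_{\DD\setminus\overline B}(\Gamma_1)\vee\G_{\DD\setminus\overline B}(\Gamma_2).
\]
\end{prop}

The idea is to find a Boltzmann disk that fills most of $B$, and to resample it without changing $\fH$.

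\subsection{Holes of arbitrary shape}

Let $S_0$ be either $\partial Q^n$ or a single boundary vertex. Let $U(S,\rho)$ be the set of faces with a vertex within distance $\rho$ of $S$. Independently of the map, sample a geometric integer $m$, a uniform $\rho_0\in(0,1)$, and a uniform $\rho\in(\rho_0,2\rho_0)$. For $i=1,\dots,m$, choose a uniform face of $U(S_{i-1},\rho_0)$, and add its vertices to $S_{i-1}$ to obtain $S_i$. Put $S=S_m$. The \emph{holes} are the edge-connected components of the faces not in $U(S,\rho)$.

\begin{lem}\label{holes}
\begin{enumerate}
\item Given everything outside them, the holes of perimeter greater than $2$ are independent disks.
\item In the limit, $(S,\rho)$ is conditionally independent of the $\Gamma_i$ given $\fH$. For every compact connected $C\supset S_0$ and every $\delta>0$, with positive conditional probability $C\subset\{d(\cdot,S)<\rho\}$ and $\{d(\cdot,S)\le\rho\}\subset B_\delta(C)$.
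\item If $S_0=\partial Q^n$, the macroscopic holes, ordered by perimeter, converge to Brownian disks. Their interiors are mapped bijectively, by measure-preserving local isometries, onto the components of $\{d(\cdot,S)>\rho\}$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $U(S,\rho)$, together with the external face, is connected in the dual map. So each hole and its complement are connected in the dual map, and the hole has simple boundary. Its vertices are at distance greater than $\rho$ from $S$. Refilling it therefore changes neither $U(S,\rho)$ nor the probability of choosing $S$. This proves part 1.

Level sets of a distance function have zero area at almost every level. So the $i$th face converges to a sample from $\mu$ restricted to $\{d(\cdot,S_{i-1})<\rho_0\}$, whose conditional law depends only on $\fH$ and the earlier choices. With positive probability $\rho_0$ is small and the samples follow a fine connected net of $C$. This proves part 2.

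Let $\fl_j$ be the rescaled perimeters of the holes. By \eqref{area}, $\EE\sum\fl_j^2\le C$. The probability that some hole with $\fl_j\le\delta$ has area at least $a$ is then at most $C\delta a^{-3/2}$. So the holes of macroscopic area are among a tight number of largest ones, and these converge to Brownian disks.

The inclusion of a hole is $1$-Lipschitz. It preserves areas and small distances away from the boundary of the hole, and that boundary lies at distance $\rho+o(1)$ from $S$. In the limit, the interior is thus mapped injectively onto a connected, open and relatively closed subset of $\{d(\cdot,S)>\rho\}$; compare \cite[Lemma 7.4]{GM}. Every component contains a ball of positive area, so every component arises.
\end{proof}

\subsection{Proof of Proposition \ref{local}}

\step{Step 1: resampling.} Take $S_0=\partial Q^n$. Let $V^n$ be the $j$th largest hole, rooted at a uniform boundary edge. We work on the event that it is macroscopic, and let $O$ be the corresponding component.

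Fix a finite partition of the space of rescaled disks, with cell boundaries that are null in the limit. Resample $V^n$ and its colorings, conditionally on the outside and on the cell containing $V^n$. Let the partition become finer slowly as $n\to\infty$. The new decorated map $\widetilde Q^n$ has the same law as the old one, and the new hole has the same limit as $V^n$. Apply Proposition \ref{annealed} to the new hole. Given all of the original limiting data, its first loop ensemble is a CLE$_6$ on this Brownian disk.

\step{Step 2: the limiting surface does not change.} Let $u,v$ be uniform vertices of $Q^n$, and choose a geodesic between them independently of $\rho$. It has $O(n^{1/4})$ vertices. A vertex can be on $\partial V^n$ only if $\rho$ is within two edge lengths of its distance to $S$. Given $\rho_0$, $S$ and the map, this has probability $O(n^{-1/4}/\rho_0)$. So the number of visits of the geodesic to $\partial V^n$ is tight.

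Replace each portion of the geodesic inside $V^n$ by a geodesic of the new hole between the corresponding points. Each replacement changes the length by $o(1)$. Thus the distance in $\widetilde Q^n$ is at most $d(u,v)+o(1)$ in probability. The situation is symmetric in the two maps.

In the limit, the natural identification of the two surfaces off $\partial O$ is a local isometry, and it preserves the distance between almost every pair of points. Since $\mu(\partial O)=0$, it extends to an isometry preserving the measure and the boundary path. So the two limits have the same $(\fH,S,\rho)$, and the same loop segments outside $\overline O$.

\step{Step 3: conclusion.} By the equality in law in Step 1, we now know the conditional law of the segments of $\Gamma_1$ in $O$, given $(\fH,S,\rho,O)$ and the segments of $\Gamma_1,\Gamma_2$ outside $\overline O$. It is the law of the CLE$_6$ segments on the Brownian disk defined by the internal metric and the measure of $O$. The orientation plays no role here. This law depends only on $\fH$ and $O$.

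Fix a compact square $K\subset B$. Let $E$ be the event that some component $O$ satisfies $K\subset O$ and $\overline O\subset B$. This event is determined by $(\fH,S,\rho)$, and $\PP[E\mid\fH]>0$ by Lemma \ref{holes}. Sum the preceding statement over $j$. On $E$, the segments of $\Gamma_1$ in $K$ are then conditionally independent of the segments of $\Gamma_1,\Gamma_2$ outside $\overline B$, given $(\fH,S,\rho)$.

The pair $(S,\rho)$ is conditionally independent of $(\Gamma_1,\Gamma_2)$ given $\fH$. We can therefore drop both $(S,\rho)$ and $E$ from the conditioning. Finally, $\Gamma_1$ is independent of $\fH$. Letting $K$ increase to $B$ completes the proof. \qed

\section{A quenched one-arm estimate}\label{sec-arm}

Let $\beta$ be as in Lemma \ref{noise}. Let $\mathcal A_r(z)$ be the event that some loop meets both $\BB_{3r^{1+\beta}}(z)$ and the complement of $\overline{\BB_{r/2}(z)}$. The main result of this section is the following.

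\begin{prop}\label{arm}
Let $K\subset\DD$ be compact and $\delta>0$. There are numbers $\theta_r\to0$ and $\fH$-measurable events $T_r(z)$, with $\PP[T_r(z)]\ge1-\delta$ for all $z\in K$ and all small $r$, such that the following is true. For any finite sets $K_r\subset K$, with probability tending to $1$ as $r\to0$,
\[
\nu(\mathcal A_r(z))\le\theta_r\qquad\text{for all }z\in K_r\text{ such that }T_r(z)\text{ occurs}.
\]
\end{prop}

We first show that white crossings can be blocked with non-negligible probability given the map. We then apply this to collars, at many scales.

\subsection{Crossing probabilities given the map}

Let the boundary of a disk $D$ be divided into consecutive arcs $I_1,I_2,I_3,I_4$. A \emph{white crossing} is a white path attached to $I_1$ and $I_3$. Let $\Psi(D)$ be the conditional probability, given the map, that there is none.

\begin{prop}\label{rsw}
If the rescaled lengths of the four arcs have positive limits, then $\Psi(D)$ is bounded below in probability.
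\end{prop}

\begin{proof}
\step{Step 1: successive crossings.} Explore from the corner between $I_1$ and $I_2$, with black arc $I_2$. The white arc consists of $I_1,I_4,I_3$, in this order. Let $D'$ be the bubble containing the corner between $I_4$ and $I_3$.

If $D'$ contains no edge of $I_1$, the exploration has touched $I_4$. By Lemma \ref{contacts}, w.h.p.\ a black path joins $I_2$ to $I_4$, so there is no white crossing.

Otherwise $D'$ has four macroscopic arcs: $I_1'\subset I_1$, an arc $I_2'$ made of sides of revealed faces, $I_3'\subset I_3$, and $I_4$. In this case there is w.h.p.\ a white crossing of $D$. It is formed by the ancestor line and a white half-circuit in $D'$ around the closing face.

In the second case, repeat the procedure in $D'$. Let $\kappa$ be the number of times that the second case occurs before the first. In the limit we see successive SLE$_6$'s in nested quadrilaterals, each harder to cross than the first. By Cardy's formula, the conditional probability of stopping at each stage is bounded below by a positive function of $\fH$. Hence $\kappa$ is tight.

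\step{Step 2: an upper bound for pivotal faces.} Let $\mathcal N$ be the event that some black path attached to $I_2$ and $I_4$ has no vertex on $I_3$. On $\mathcal N$, let $N$ be the number of black faces whose change of color creates a white crossing. Off $\mathcal N$, put $N=0$. We claim that
\begin{equation}\label{piv}
\EE N^2\le Cn^{1/2}.
\end{equation}
In the unexplored component adjacent to $I_3$, peel edges that belong to $I_1$ or to revealed white faces. Stop when none is left or when a face touches $I_3$. On $\mathcal N$ the latter does not happen, so we end with a disk $D^*$ whose boundary contains $I_3$.

A face counted by $N$ is adjacent to $I_1$ or to its white cluster, so it lies outside $D^*$. It is also adjacent to the white cluster of $I_3$, so it has a side $e$ on $\partial D^*$ with $e\leftrightarrow I_3$ in $D^*$. Let $\ell^*$ be the number of boundary edges of $D^*$. By \eqref{area}, $\EE(\ell^*)^2\le C\EE|D|\le Cn$. Lemma \ref{second} now gives \eqref{piv}.

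\step{Step 3: a lower bound.} Let $F$ be the event that $\kappa\ge1$ and $D'$ has no white crossing. Explore $D'$ in the mirror orientation from the corner between $I_1'$ and $I_4$, with black arc $I_4$. By Step 1, on $F$ this exploration w.h.p.\ touches $I_2'$ before $I_3'$. By Lemma \ref{contacts}, before it touches $I_3'$, black paths from $I_4$ reach at least of order $n^{1/4}$ vertices of $I_2'$.

Apart from boundedly many, each of these vertices belongs to a white face $q$ revealed in the first exploration before it touched $I_3$. The face $q$ also contains a junction, which is on $I_2$ or joined to it by earlier black faces. Changing $q$ to black thus produces a configuration in $\mathcal N$.

Let $N'$ be the number of white faces with this property if $D$ has a white crossing, and let $N'=0$ otherwise. We have shown that $N'/n^{1/4}$ is bounded below in probability on $F$.

\step{Step 4: flipping a face.} The event $G=\{\Psi(D)<c\}$ depends only on the map, and $\PP[G\cap\mathcal N]\le c$. Changing one face from white to black divides the probability of a configuration by $3$. Therefore, by \eqref{piv},
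\[
\EE[N';G]=3\,\EE[N;G]\le Cn^{1/4}c^{1/2}.
\]
Together with Step 3, this gives $\lim_{c\to0}\limsup_n\PP[G\cap F]=0$.

We show by induction on $k$ that $\lim_{c\to0}\limsup_n\PP[G,\kappa=k]=0$, for all sequences of disks as in the statement. For $k=0$ there is w.h.p.\ no white crossing, so the probability is at most $c+o(1)$. For $k\ge1$, the colors in $D'$ are fresh given the map and the first exploration. Hence, for any $c'>0$,
\[
\PP[G,\kappa=k]\le\PP[\Psi(D')<c',\ \kappa=k]+\PP[G\cap F]/c'.
\]
The first term is small for small $c'$, by the induction hypothesis applied to $D'$. The second is then small for small $c$. Since $\kappa$ is tight, the proposition follows.
\end{proof}

\subsection{Collars}

The \emph{$s$-collar} of a disk $V$ is the set of faces with a vertex within distance $s$ of $\partial V$. A white path \emph{crosses} it if it stays in the collar, is attached to $\partial V$, and has a vertex at distance at least $s$ from $\partial V$. Let $\Psi_s(V)$ be the conditional probability, given the map, that there is no such path. Call $V$ \emph{$(s,\Lambda,c)$-bad} if its $s$-collar has area at most $\Lambda s^4$ and $\Psi_s(V)<c$. This property depends only on the collar.

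\begin{lem}\label{collar}
For all $\Lambda,\delta>0$ there is $c>0$ with the following property. For each $s>0$ and all large $n$, a disk $V$ of any perimeter satisfies
\[
\EE\big[|V|;\ V\text{ is }(s,\Lambda,c)\text{-bad}\big]\le\delta\,\EE|V| .
\]
\end{lem}

\begin{proof}
The statement depends on $s$ and $n$ only through $sn^{1/4}$, so we take $s=1$. By \eqref{area}, $|V|/\EE|V|$ is uniformly integrable. It suffices to show that $\PP[V\text{ is bad}]\to0$ along any sequence with $n\to\infty$, $c\to0$, and rescaled perimeter tending to some $\fl\in[0,\infty]$.

If $\fl=0$, the diameter tends to $0$, and $\Psi_1=1$ w.h.p. If $\fl=\infty$, then $V$ converges locally to the Brownian half-plane (\cite[Proposition 4.6]{GM19}, \cite[Theorem 1.12]{GM17}). The collar of the half-plane has infinite area, so $V$ is not bad w.h.p.

Let $0<\fl<\infty$. Cut the boundary into finitely many arcs $I$, so short that with probability close to $1$ each tripled arc $3I$ has diameter less than $1/2$. Fix such an $I$. Apply Lemma \ref{holes} with $S_0$ the antipodal vertex, and with a compact connected set $C$ that contains $S_0$ and $\{d(\cdot,I)\ge1/2\}$ but avoids $3I$. Let $E$ be the event that some hole $D$ has $3I$ on its boundary and lies within distance $3/4$ of $I$. The conditional probability of $E$ given the map is bounded below in probability.

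In the hole containing $3I$, put $I_1=I$, let $I_2,I_4$ be the two parts of $2I\setminus I$, and let $I_3$ be the rest of the boundary. The perimeter of this hole is tight, so Proposition \ref{rsw} applies. On $E$, a white path from $I$ that crosses the collar contains a white crossing of $D$. Let $\Psi^I$ be the conditional probability, given the map, that there is no such path. Then $\Psi^I\ge\Psi(D)$ on $E$, and for $p>0$,
\[
\PP\big[\Psi^I<c,\ \PP[E\mid V]\ge p\big]\le p^{-1}\PP[E,\ \Psi(D)<c].
\]
So $\Psi^I$ is bounded below in probability on the event that $3I$ is short. Harris' inequality gives $\Psi_1(V)\ge\prod_I\Psi^I$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{arm}}

\step{Step 1: typical points.} Put $s_k=8^{-k}$. Choose $k_0,k_1$ with
\[
s_{k_0}\asymp r^{\frac56(1+\beta/3)},\qquad s:=s_{k_1}\asymp r^{\frac56(1+2\beta/3)} .
\]
The number $M$ of integers in $[k_0,k_1]$ is at least $\beta k_1/5$ for small $r$. Let $T_r(z)$ be the event that
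\[
\BB_{4r^{1+\beta}}(z)\subset B_{s/2}(z),\qquad B_{\Lambda s_{k_0}}(z)\subset\BB_{r/4}(z),\qquad \mu(B_s(z))\ge s^5,
\]
that $4s_{k_0}<\hgt(z)<1/s$, and that at least $3M/4$ of the scales $s_k$, $k\in[k_0,k_1]$, are $\Lambda$-regular for $z$. By Lemma \ref{typical} and Markov's inequality, we can fix $\Lambda$ so that $\PP[T_r(z)]\ge1-\delta$ for all $z\in K$ and all small $r$.

\step{Step 2: few faces lie in many bad disks.} Choose $\delta_1$ with $2\delta_1^{1/4}\le8^{-50/\beta}$. Let $c$ be given by Lemma \ref{collar} for $\Lambda$ and $\delta_1$.

Fix $u\in s\mathbb Z$ with $3s_{k_0}<u\le1/s+s$. For a face $y$, let $V_k(y)$ be the component containing $y$, if there is one, of the faces not in $U(\partial Q^n,u-3s_k)$. As in Lemma \ref{holes}, these components are disks given the faces removed. Since $u-2s_k<u-3s_{k+1}$, the $s_k$-collar of $V_k(y)$ is removed before stage $k+1$.

Fix a set of $m$ indices. Apply Lemma \ref{collar} at these indices, from the last to the first. The expected area of the set of faces $y$ for which $V_k(y)$ is $(s_k,\Lambda,c)$-bad at all of them is at most $C\delta_1^m$, for large $n$.

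Call $y$ \emph{exceptional} if, for some $u$, at least $M/4$ of the $V_k(y)$ are bad. The expected area of the exceptional faces is at most
\[
Cs^{-2}\,2^M\delta_1^{M/4}\le Cs^8 .
\]
So with probability at least $1-Cs^3$, their area is less than $s^5/2$. We work on this event.

\step{Step 3: many independent collars.} Suppose that $T_r(z)$ occurs, and let $u$ be a multiple of $s$ nearest to $\hgt(z)$. For large $n$, the faces approximating $B_s(z)$ all have the same disks $V_k$, and they lie beyond all the collars. Their area exceeds $s^5/2$, so fewer than $M/4$ of these disks are bad.

If $s_k$ is regular, every Hausdorff limit of $V_k$ is a continuum that contains $z$ and lies in $\{\hgt\ge\hgt(z)-4s_k\}$. So for large $n$, the disk $V_k$ has area at most $\Lambda s_k^4$ and lies within $o(1)$ of $\BB_{r/4}(z)$. There are therefore at least $M/2$ regular indices with $\Psi_{s_k}(V_k)\ge c$. Their collars are disjoint. Given the map, the probability that white paths cross all of them is at most $\theta_r:=(1-c)^{M/2}$, which tends to $0$.

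If $\Gamma_i\in\mathcal A_r(z)$, then for large $n$ the white faces along the approximating loop cross all of these collars. The collection of collars is determined by $u$, a set of indices, and a component of area at least $s^5/2$. For fixed $r$, the number of such choices is tight in $n$. The law of large numbers over the colorings $i=1,2,\dots$ thus holds simultaneously for all choices, uniformly in $n$. Letting $n\to\infty$, and then letting the number of colorings tend to infinity, gives $\nu(\mathcal A_r(z))\le\theta_r$. \qed

\section{Proof of main theorems}\label{sec-final}

\subsection{Proof of Theorem \ref{main}}

Let $f$ be local with $\EE f(\Gamma_1)=0$. We show that $\nu(f)=0$ almost surely.

Let $B_1,\dots,B_m$ be the squares of $\mathcal W_r$ from Lemma \ref{noise}, with centers $z_i$. Put $\mathcal H_i=\G_{\DD\setminus(B_{i+1}\cup\dots\cup B_m)}$. Under the CLE$_6$ law, write
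\[
f=f_0+\sum_{i=1}^m\Delta_i,\qquad f_0=\EE[f\mid\mathcal H_0],\qquad \Delta_i=\EE[f\mid\mathcal H_i]-\EE[f\mid\mathcal H_{i-1}] .
\]
By Jensen's inequality and Lemma \ref{noise}, $\EE[\nu(f_0)^2]\le\|f_0\|_2^2\to0$ as $r\to0$.

By Lemma \ref{factor}, $\Delta_i$ has conditional mean zero given $\G_{\DD\setminus B_i}$. For $j<i$, the increment $\Delta_j$ is $\G_{\DD\setminus B_i}$-measurable. Proposition \ref{local} therefore gives
\begin{equation}\label{orth}
\EE[\nu(\Delta_i)\nu(\Delta_j)]=\EE[\Delta_i(\Gamma_1)\Delta_j(\Gamma_2)]=0\qquad\text{for }j<i .
\end{equation}

The event $\mathcal A_i=\mathcal A_r(z_i)$ is determined by segments in an annulus that avoids all the squares, so $\mathcal A_i\in\mathcal H_0$. For small $r$, off $\mathcal A_i$ no segment on which $f$ depends meets $B_i$. Thus $f\mathbf 1_{\mathcal A_i^c}$ is $\G_{\DD\setminus B_i}$-measurable, and $\Delta_i=0$ off $\mathcal A_i$. By \eqref{orth} and the Cauchy--Schwarz inequality,
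\begin{equation}\label{key}
\EE[\nu(f-f_0)^2]=\sum_i\EE[\nu(\Delta_i)^2]\le\sum_i\EE\big[\nu(\mathcal A_i)\,\Delta_i(\Gamma_1)^2\big].
\end{equation}

Apply Proposition \ref{arm} to the points $z_i$, and let $G_r$ be the event in its conclusion. Then
\[
\nu(\mathcal A_i)\le\theta_r+\mathbf 1_{T_r(z_i)^c}+\mathbf 1_{G_r^c}.
\]
We have $\sum_i\EE\Delta_i^2\le\|f\|_2^2$, and $T_r(z_i)$ is independent of $\Gamma_1$. Burkholder's inequality gives $\|\sum_i\Delta_i^2\|_2\le C\|f\|_\infty^2$. So the right side of \eqref{key} is at most
\[
(\theta_r+\delta)\|f\|_2^2+C\|f\|_\infty^2\,\PP[G_r^c]^{1/2}.
\]
Letting $r\to0$ and then $\delta\to0$ shows that $\nu(f)=0$.

Local functions are dense in $L^2$, and the mean of $\nu$ is the CLE$_6$ law. Hence $\nu$ is almost surely the CLE$_6$ law, and the $\Gamma_i$ are i.i.d.\ and independent of $\fH$. By Proposition \ref{annealed}, each $\eta_i$ is the SLE$_6$ determined by $\Gamma_i$, in quantum natural time. This identifies every subsequential limit. \qed

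\subsection{Proof of Theorem \ref{fixed}}

Following the restriction idea of \cite{BCFS}, we couple maps of nearly equal size so that they differ only in a small region. Let $\mathcal L_N^n$ be the law of the decorated map with $N$ faces, and let $\ell$ be its number of boundary edges. We claim that, in the L\'evy--Prokhorov distance,
\begin{equation}\label{equi}
\lim_{\delta\to0}\limsup_{n\to\infty}\ \sup_{|N/n-\fa|,\,|N'/n-\fa|\le\delta}\operatorname{dist}(\mathcal L_N^n,\mathcal L_{N'}^n)=0 .
\end{equation}
This suffices. Indeed, the Boltzmann law conditioned on $|N/n-\fa|\le\delta$ is a mixture of these laws. By Theorem \ref{main}, it converges to the limit conditioned on $|\mu(H)-\fa|\le\delta$. Then \eqref{equi} shows that these conditioned laws converge as $\delta\to0$, and that $\mathcal L^n_{N_n}$ has the same limit.

Fix $\ep>0$, and let $x$ be the target of the $k$ explorations. Using one more independent coloring, explore from $x$ for a small time $t$. Record the explored region, including the contents of its bubbles and all the colorings. Suppose that it has $N_t$ faces, and that the unexplored disk has $\ell_t$ boundary edges.

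Given that the map has $N$ faces, this record has density $p_{\ell_t}(N-N_t)/p_\ell(N)$ with respect to its Boltzmann law. By \eqref{area}, the density tends to $1$ in probability as $n\to\infty$ and then $t\to0$, uniformly for $N/n$ near $\fa$. Fix $t$ so that the two laws are within $\ep$ in total variation.

Under the Boltzmann law, the explored region contains a ball around $x$. Let $B$ be the first bubble of the auxiliary exploration with rescaled perimeter at least $\alpha$. By Theorem \ref{gm} and Lemma \ref{half}, for small $\alpha$ the following hold with probability at least $1-\ep$.
\begin{itemize}
\item The bubble $B$ is closed before time $t$. Its perimeter, area and internal diameter are at most $\ep$.
\item Each of the $k$ colorings has a white half-circuit around $x$ in the explored region. It encloses a neighborhood of $B$, and the enclosed region has diameter at most $\ep$.
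\end{itemize}
These events depend only on the record. So they have probability at least $1-2\ep$ given that the map has $N$ faces.

Suppose that $B$ has $\ell'$ boundary edges, and that there are $N_0$ faces outside it. Given $N$ faces in all, the configuration outside $B$ has density $p_{\ell'}(N-N_0)/p_\ell(N)$ with respect to its Boltzmann law. By \eqref{area}, this is asymptotically uniformly continuous in $N/n$ when the rescaled perimeter of $B$ lies in $[\alpha,\ep]$. For small $\delta$, we can thus couple the maps with $N$ and $N'$ faces so that, with probability $1-O(\ep)$, they agree outside $B$ and both have the listed properties.

On this event, distances and areas differ by $O(\ep)$. The loops agree outside the half-circuits. The explorations agree step by step until the junction passes the half-circuit. From then on both stay within $O(\ep)$ of $x$, because the junctions lie in order on the chordal interface. This proves \eqref{equi}. \qed

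\subsection{Proof of Theorem \ref{cardy}}

Take infinitely many independent colorings for each of the three explorations, and apply Theorem \ref{main} to each family on a joint coupling. It suffices to treat the first coordinate.

Let $D$ be the limiting bubble containing $a$ for an exploration from $b$ to $c$. Let $\gamma$ be the closure of $\partial D\cap\DD$. This is the scaling limit of the white crossing from the arc $ab$ to the arc $ca$ that lies nearest to the arc $bc$. So Smirnov's theorem \cite{Sm,CN} says that $\PP[z\in\overline D\mid\fH]$ is the first coordinate of $\phi(z)$.

Each fixed point of $\overline\DD$ almost surely avoids $\gamma$. By compactness, $\PP[\gamma\cap B_{2\rho}(z)\ne\emptyset\mid\fH]\to0$ as $\rho\to0$, uniformly in $z$.

Cover $Q^n$ by a tight number of balls of radius $\rho$, chosen as a function of the map. For a face $v$ in one of these balls, $E_a(v)$ is implied by the event that the ball lies in the bubble, and it implies that the ball meets the bubble. Suppose that the center of the ball converges to $z$ and that $\gamma$ avoids $B_{2\rho}(z)$. By the convergence of bubbles in Theorem \ref{gm}, both events then agree with $\{z\in\overline D\}$ for large $n$.

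Apply the law of large numbers over the colorings to these finitely many events. By Theorem \ref{main}, the limiting bubbles are i.i.d.\ given $\fH$. Hence, asymptotically and uniformly in $v$, the probability $\PP[E_a(v)\mid Q^n]$ differs from the first coordinate of $\phi(\pi(v))$ by a quantity that tends to $0$ with $\rho$. \qed

\end{document}
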